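\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\def\e{\varepsilon}
\def\p{{\mathfrak p}}
\def\q{{\mathfrak q}}
\def\Q{{\bf Q}}
\def\A{{\bf A}}
\def\F{{\cal F}}
\def\Nm{{\rm N}}
\def\vol{{\rm vol}}
\def\ur{{\rm ur}}

\begin{document}

\title{\large\bf ICOSAHEDRAL EXTENSIONS AND\\ HILBERT CUSP FORMS OF WEIGHT ONE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\subsection*{1. Introduction}

No formula is known for the number of cusp forms of weight one and given level. A newform of weight one corresponds to a two-dimensional Artin representation \cite{DS,RT}, whose projective image is dihedral or is one of $A_4$, $S_4$, $A_5$. Class field theory counts the dihedral forms. The others are expected to be very rare, and the hardest to control are the icosahedral ones.

\medskip
Over $\Q$, for prime level $q$ and quadratic character, Duke \cite{D} lowered the trivial exponent $1$ of $q$ in the bound for the dimension to $11/12+\e$. Michel and Venkatesh \cite{MV} reached $6/7+\e$ in 2002. Much better bounds are known for octahedral forms \cite{K,BG}, but for icosahedral forms I know of no exponent below $6/7$ over any number field. Our purpose is to prove one, by a different method, over the fields which contain $\sqrt5$. Put
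$$
\theta=1-\frac{3\pi}{16\sqrt{15}}=0.8479\ldots\;<\;\frac67=0.8571\ldots\,.
$$
For a totally real field $K$, let $S_1(\q,\chi)$ be the space of holomorphic Hilbert cusp forms over $K$ of parallel weight one, level $\q$ and central character $\chi$.

\medskip\noindent
{\bf Theorem 1.} {\sl If $K$ is totally real and contains $\sqrt5$, then for all $\q$ and $\chi$
$$
\dim S_1(\q,\chi)\ll \Nm\q^{\,\theta+\e},
$$
where the implied constant depends only on $K$ and $\e$.}

\bigskip
The arguments of \cite{D,MV} rest on the approximate orthogonality of Fourier coefficients. Ours counts Galois representations directly. A projective representation with conductor of norm $N$ determines a set of measure about $1/N$ in the adelic quotient of a form of $PGL_2$. We move these sets by Hecke correspondences at ideals of norm about $L$, which should multiply their measure by about $L^2$. The sets which then cover a given point determine algebraic points of $PGL_2$, and two facts about these points conflict. First, they have small height and lie close to a few cosets of a torus at each ramified prime, so the product formula puts them on a hypersurface of bounded degree. Second, heavy overlapping lowers the dimension of the space of equations which they satisfy. Hence there is little overlapping, and there are at most about $N/L^2$ representations.

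The model is the abelian argument of Ellenberg and Venkatesh \cite{EV}, in which torsion ideal classes are translated by small primes. The first fact is proved by the determinant method of Bombieri and Pila \cite{BP} and Heath-Brown \cite{HB}, with bases adapted to a filtration as in \cite{FW,CZ}. Twists of the polyhedral groups were used by Beukers \cite{B} to study generalized Fermat equations.

\medskip
Since the count makes no use of automorphic forms, it applies over every number field and needs no condition at the infinite places.

\bigskip\noindent
{\bf Theorem 2.} {\sl Let $K$ be any number field. The number of quintic extensions of $K$ with discriminant in $5K^{\times2}$ which are unramified at the finite primes not dividing $5\q$ is $O(\Nm\q^{\,\theta+\e})$. In particular, if $\sqrt5\in K$ then $K$ has $O(\Nm\q^{\,\theta+\e})$ extensions with Galois group $A_5$ unramified at the finite primes not dividing $\q$. The implied constants depend only on $K$ and $\e$.}

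\bigskip
Over $\Q$ the proof has a consequence for forms of weight two. Let ${\bf T}_q$ be the ring generated by the Hecke operators $T_p$, $p\nmid 5q$, on $S_2(\Gamma_0(q))$.

\bigskip\noindent
{\bf Corollary.} {\sl The number of homomorphisms ${\bf T}_q\to{\bf F}_5$ is $O(q^{\theta+\e})$. For squarefree $q$ it is $O(q^{\theta'+\e})$, where $\theta'=1-\pi\sqrt6/40=0.8076\ldots\,$.}

\bigskip\noindent
Representations mod $\ell$ are usually counted by means of Serre's modularity conjecture and the dimension of a space of cusp forms, as in \cite{A}. Here that dimension is $q^{1+o(1)}$, and the Corollary saves a power over it.

Two limitations should be stated. The expected exponent in Theorem~1 is $1/2$, which is far from $\theta$. Also, the method does not improve the exponent $6/7$ for weight one forms over $\Q$ itself, for the reason given in the Remark of Section~5.

\subsection*{2. Twists of a polyhedral group}

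Let $K$ be a number field and $\Gamma={\rm Gal}(\bar K/K)$. For each place $v$ fix an embedding $\bar K\subset\bar K_v$, with decomposition group $\Gamma_v$, and extend the normalized absolute value $|\cdot|_v$ to $\bar K_v$. For finite $v=\p$ let $\varpi$ be a uniformizer of $K_v$, let $I_v$ be the inertia group, and let $O_v\subset O_v^\ur\subset\bar O_v$ be the rings of integers of $K_v\subset K_v^\ur\subset\bar K_v$. We use the product formula in the following form: if $\alpha\in\bar K^\times$ and $|{}^\sigma\alpha|_v\le C_v$ for all $\sigma\in\Gamma$ and all $v$, where almost all $C_v$ equal $1$, then $\prod_vC_v\ge1$.

Elements of $PGL_2$ are always represented by matrices of determinant one, and $\|g\|_v$ is the largest absolute value of an entry of $g$.

\medskip
Fix a $\Gamma$-stable subgroup $G\subset PGL_2(\bar K)$ isomorphic to $S_4$ or $A_5$. Fix also a finite set $S_0$ of places, containing those above $2,3,5,\infty$, such that $G\subset PGL_2(O_v^\ur)$ for $v\notin S_0$. Implied constants may depend on these data and on $\e$. We shall count continuous cocycles $\xi:\Gamma\to G$, where $\xi_{\sigma\tau}=\xi_\sigma\,{}^\sigma\xi_\tau$. For $v\notin S_0$ the restriction of $\xi$ to $I_v$ is a homomorphism whose image is cyclic of some order $e_v\le5$. We call $\xi$ ramified at $v$ if $e_v>1$.

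By a {\it packet} we mean a nonempty set $\cal C$ of cocycles which have the same set $S$ of ramified places outside $S_0$ and the same restriction to $\Gamma_v$ for each $v\in S\cup S_0$. A packet is finite by Hermite's theorem. Until Section~5 we fix one and put
$$
N=\prod_{\p\in S}\Nm\p .
$$

Each $\xi\in\cal C$ defines a quaternion algebra over $K$,
$$
B_\xi=\{b\in M_2(\bar K)\,;\ \xi_\sigma\,{}^\sigma b\,\xi_\sigma^{-1}=b\ \hbox{ for all }\sigma\in\Gamma\}.
$$
If $v\notin S\cup S_0$ then the restriction of $\xi$ to $\Gamma_v$ is unramified and has values in $PGL_2(O_v^\ur)$. Since Azumaya algebras over $O_v$ are split, there is $k_{\xi,v}\in PGL_2(\bar O_v)$ with ${}^\sigma k_{\xi,v}=\xi_\sigma^{-1}k_{\xi,v}$ for $\sigma\in\Gamma_v$, and $B_\xi$ is split at $v$. So the algebras $B_\xi$ agree at every place, and they are all isomorphic to one algebra $B$.

Let $H={\rm Aut}(B)$, so that $H(K)=B^\times/K^\times$, and let $Y$ be the $K$-variety of algebra isomorphisms $B\to M_2$. It is a torsor under $PGL_2$ on the left and under $H$ on the right. The map $B\cong B_\xi\subset M_2(\bar K)$ is a point $y_\xi\in Y(\bar K)$, and
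\begin{equation}
{}^\sigma y_\xi=\xi_\sigma^{-1}y_\xi\qquad(\sigma\in\Gamma).\label{gal}
\end{equation}

We now choose base points $z_v\in Y(\bar K_v)$. For $v\in S\cup S_0$ take $z_v=y_{\xi_0}$, with $\xi_0\in\cal C$ fixed. For the other $v$ take a point of $Y(K_v)$ which maps the completion of a fixed maximal order of $B$ onto $M_2(O_v)$. For finite $v$ let $U_v\subset H(K_v)$ be the image of the unit group of the order
$$
{\cal O}_v=\{b\in B\otimes K_v\,;\ z_v(b)\in M_2(\bar O_v)\}.
$$
For infinite $v$ let $U_v=\{h\in H(K_v)\,;\ \|z_vhz_v^{-1}\|_v\le2\}$. Put $U=\prod_vU_v$ and let $U_f$ be its finite part. We give $H(\A)$ the Tamagawa measure, for which
$$
X=H(K)\backslash H(\A)
$$
has volume $2$ whatever $B$ may be \cite[Chapter III, \S2]{V}.

\medskip\noindent
{\bf Lemma 1.} {\sl (a) Let $v\in S$ and $e=e_v$. There are $t_v\in PGL_2(O_v^\ur)$ and an integer $0<j<e$ such that $t_v\,\xi(I_v)\,t_v^{-1}$ is diagonal and $t_vz_vU_vz_v^{-1}t_v^{-1}$ lies in the group
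$$
D_v=\{g\in PGL_2(\bar O_v)\,;\ |g_{12}|_v\le|\varpi|_v^{j/e},\ |g_{21}|_v\le|\varpi|_v^{1-j/e}\}.
$$
(b) We have $\vol(U)\gg N^{-1-\e}$.}

\medskip\noindent
{\bf Proof:} (a) The cyclic group $\xi(I_v)$ has order prime to the residue characteristic, so some $t_v$ diagonalizes it. Write $d_\tau=t_v\xi_\tau t_v^{-1}={\rm diag}(1,\zeta_\tau)$, up to scalars, for $\tau\in I_v$. Then $\zeta$ is the character by which $I_v$ acts on $\varpi^{j/e}$, for some $0<j<e$. By (\ref{gal}) the isomorphism $t_vz_v$ maps $B\otimes K_v^\ur$ onto the algebra of matrices $g$ with ${}^\tau g=d_\tau^{-1}gd_\tau$ for $\tau\in I_v$. The integral matrices in this algebra form the order
\begin{equation}
\begin{pmatrix}O_v^\ur&\varpi^{j/e}O_v^\ur\\ \varpi^{1-j/e}O_v^\ur&O_v^\ur\end{pmatrix}.\label{ord}
\end{equation}
Its inverse image is $\Gamma_v$-stable, because $\xi$ has integral values, and so equals ${\cal O}_v\otimes O_v^\ur$ by unramified descent. This gives (a).

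(b) Up to a factor depending on $K$, the Tamagawa measure is the product of the local measures attached to the invariant form ${\rm trd}(b_1[b_2,b_3])$ on $B/K$. For $v=\p\notin S_0$ the measure of $U_v$ is $\Nm{\mathfrak d}_v^{-1}(1-\Nm\p^{-1})^{-1}$ times the proportion of units in ${\cal O}_v$, where ${\mathfrak d}_v$ is the reduced discriminant. If $v\notin S$ this is $1-\Nm\p^{-2}$. If $v\in S$ then (\ref{ord}) shows that ${\mathfrak d}_v=\p$ and that ${\cal O}_v$ modulo its radical is a quadratic \'etale algebra, so the measure is at least $1/(2\Nm\p)$. For $v\in S_0$ the measure is positive and depends only on the restriction of $\xi$ to $\Gamma_v$, for which there are finitely many possibilities.~$\Box$

\medskip
Next we move the packet by Hecke correspondences. Let $R$ be a positive integer and $P\ge2$, and put $L=(2P)^R$. Let $\cal P$ be the set of primes $\p\notin S\cup S_0$ with $P\le\Nm\p\le2P$. For such a prime $H(K_\p)/U_\p$ is the set of vertices of a tree of valency $\Nm\p+1$. Two elements of $H(\A)/U_f$ are {\it $\p$-neighbours} if they are adjacent at $\p$ and equal elsewhere. They are {\it neighbours} if this holds for some $\p\in\cal P$.

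Define $h_\xi\in H(\A)$ by
$$
h_{\xi,v}=y_\xi^{-1}z_v\quad(v\in S\cup S_0),\qquad h_{\xi,v}=y_\xi^{-1}k_{\xi,v}z_v\quad(v\notin S\cup S_0).
$$
These components are fixed by $\Gamma_v$, by (\ref{gal}), and almost all of them lie in $U_v$. For $h\in H(\A)$ and $1\le i\le R$ put
$$
\F_0(h)=\{a\,y_\xi\gamma\,;\ a\in G,\ \xi\in{\cal C},\ \gamma\in H(K),\ \gamma h\in h_\xi U\},\qquad
\F_i(h)=\bigcup_{h'}\F_{i-1}(h'),
$$
where $h'$ runs over the neighbours of $h$. These subsets of $Y(\bar K)$ depend only on $hU_f$, and $\F_i(\gamma h)=\F_i(h)\gamma^{-1}$ for $\gamma\in H(K)$. They are $\Gamma$-stable, since ${}^\sigma y\in Gy$ for each of their points. The local coordinate of a point $y$, as seen from $h$, is
$$
g_v(y)=y\,h_vz_v^{-1}\in PGL_2(\bar K_v).
$$

\medskip\noindent
{\bf Lemma 2.} {\sl Let $0\le i\le R$ and $y,y'\in\F_i(h)$.

\smallskip\noindent
(a) There are numbers $C_v(y)\ge1$, almost all equal to $1$, such that $\|g_v({}^\sigma y)\|_v\le C_v(y)$ for all $\sigma\in\Gamma$ and $\prod_vC_v(y)\ll(2P)^{i/2}$. For $v\in S$ we have $g_v(y)\in G\,t_v^{-1}D_vt_v$.

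\smallskip\noindent
(b) The entries of $y'y^{-1}$ have bounded degree and absolute multiplicative Weil height $O((2P)^i)$.

\smallskip\noindent
(c) The set of $h\in X$ with $\F_0(h)\ne\emptyset$ has measure $\gg\#{\cal C}\cdot N^{-1-\e}$.}

\medskip\noindent
{\bf Proof:} If $i=0$ then $g_v(y)$ lies in $Gz_vU_vz_v^{-1}$ for $v\in S\cup S_0$, and in $PGL_2(\bar O_v)$ otherwise. Passing to a $\p$-neighbour multiplies $g_\p(y)$ on the right by an element of norm $\Nm\p^{1/2}$ and leaves the other coordinates alone. Since ${}^\sigma y\in Gy$, this gives (a).

We have $y'y^{-1}=g_v(y')g_v(y)^{-1}$ for every $v$, and this element of $PGL_2(\bar K)$ has at most $60^2$ conjugates over $K$. So (b) follows from (a).

By (b) and Northcott's theorem $\#\F_0(h)\ll1$. The point $y_\xi\gamma$ determines $\xi$ by (\ref{gal}), and hence also $\gamma$. Thus the number of pairs $(\xi,\gamma)$ with $\gamma h\in h_\xi U$ is bounded. The integral of this number over $X$ is $\#{\cal C}\cdot\vol(U)$, so (c) follows from Lemma~1(b).~$\Box$

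\subsection*{3. Consequences of the product formula}

Let $m$ be a positive even integer. Let $W$ be the space of functions on $Y(\bar K)$ of the form $y\mapsto f(yz^{-1})$, where $f$ is a form of degree $m$ in the four entries of a matrix. This space does not depend on the choice of $z\in Y(\bar K)$. It is defined over $K$, it is stable under right translation by $H$, and its dimension is $n=\binom{m+3}{3}$. Put
$$
J_i(h)=\{\phi\in W\,;\ \phi=0\ \hbox{ on }\F_i(h)\}.
$$
This subspace is also defined over $K$.

Set $c=75/2$ if $e_v=5$ for all $v\in S$, and $c=60$ otherwise. In either case
\begin{equation}
\frac{\#G\cdot e_v}{2(e_v-1)}\le c\qquad(v\in S).\label{c}
\end{equation}

\medskip\noindent
{\bf Proposition 1.} {\sl Let $0<\lambda<3\pi/(16\sqrt c)$. There is an $m$, depending only on $\lambda$ and $c$, with the following property. If $N$ is sufficiently large and $L\le N^\lambda$, then for all $h$ and $0\le i\le R$:

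\smallskip\noindent
(a) $J_i(h)\ne0$;

\smallskip\noindent
(b) if $\F_i(h)\ne\emptyset$, then no Borel subgroup of $H(\bar K)$ stabilizes $J_i(h)$.}

\medskip\noindent
{\bf Proof:} (a) Let $f_1,\dots,f_n$ be the monomials of degree $m$. If $J_i(h)=0$ then there are points $y_1,\dots,y_n\in\F_i(h)$ with
$$
\Delta=\det\bigl(f_k(y_lz^{-1})\bigr)_{k,l}\ne0.
$$
Since $SL_2$ acts on the forms with determinant one, $\Delta$ does not depend on $z$, and we may compute it at each place with a different $z\in Y(\bar K_v)$. The conjugate ${}^\sigma\Delta$ is the same determinant for the points ${}^\sigma y_l\in\F_i(h)$. Taking $z=z_vh_v^{-1}$ we get
\begin{equation}
|{}^\sigma\Delta|_v\ll_m\prod_lC_v(y_l)^m,\label{triv}
\end{equation}
where the implied constant is $1$ for finite $v$.

For $v=\p\in S$ we can do better by taking $z=t_vz_vh_v^{-1}$. By Lemma~2(a) each point then has a coordinate $ag$ with $a\in Gt_v^{-1}$ and $g\in D_v$. Since $t_v\xi(I_v)t_v^{-1}\subset D_v$, we may restrict $a$ to a set of $\#G/e$ elements, where $e=e_v$.

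Let $r+s=m$ and let $W_{r,s}$ be the space of forms over $K_v^\ur$ of degree $r$ in the first column and $s$ in the second. If $f\in W_{r,s}$ then $f(ag)$ is a linear combination of the monomials
$$
g_{11}^{r-\mu}\,g_{21}^{\mu}\,g_{12}^{\nu}\,g_{22}^{s-\nu}.
$$
Give this monomial the weight $\mu(1-j/e)+\nu j/e$. Let $W_{r,s}(w)$ consist of those $f$ for which no monomial of weight less than $w$ occurs in $f(ag)$, for any of our $a$. If $f\in W_{r,s}(w)$ has integral coefficients, then $|f(ag)|_v\le\Nm\p^{-w}$ for all $g\in D_v$.

By comparison with the area of a triangle, at most $e^2(w+1)^2/(2j(e-j))$ pairs $(\mu,\nu)$ have weight less than $w$. As $j(e-j)\ge e-1$, it follows from (\ref{c}) that
$$
\dim W_{r,s}(w)\ge rs-c(w+1)^2.
$$
Choose an $O_v^\ur$-basis of the integral forms in $W_{r,s}$ which is adapted to the flag of subspaces $W_{r,s}(w)$. For $f$ in this basis let $w(f)$ be the largest $w$ with $f\in W_{r,s}(w)$. Then
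$$
\sum_fw(f)=\int_0^\infty\dim W_{r,s}(w)\,dw\ge\frac{2(rs)^{3/2}}{3\sqrt c}-rs.
$$
Replacing the monomials by the union of these bases multiplies the determinant by a unit. Hence $|{}^\sigma\Delta|_v\le\Nm\p^{-T}$, where
$$
T=\sum_{r+s=m}\left(\frac{2(rs)^{3/2}}{3\sqrt c}-rs\right)
=\frac{\pi m^4}{64\sqrt c}+O(m^3)
=\frac{nm}2\left(\frac{3\pi}{16\sqrt c}+O\Bigl(\frac1m\Bigr)\right).
$$
Here we used $\int_0^1(x-x^2)^{3/2}dx=3\pi/128$. Combining this with (\ref{triv}) at the other places, we get from the product formula and Lemma~2(a) that
$$
1\ll_mL^{nm/2}N^{-T}.
$$
Fix $m$ so large that $T>\lambda nm/2$. Then this is false for large $N$.

\medskip
(b) Suppose that a Borel subgroup $\cal B$ stabilizes $J=J_i(h)$. The nonzero space $J$ has a common zero, so it is not stable under $H$. Its stabilizer is therefore exactly $\cal B$, which must then be defined over $K$. So $B$ is split, and there is $z\in Y(K)$ such that $z{\cal B}z^{-1}$ is the upper triangular group.

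By the Lie--Kolchin theorem $J$ contains an eigenfunction of $\cal B$. Such a function is a binary form of degree at most $m$ in the first column of $yz^{-1}$. Therefore the point
$$
x(y)=yz^{-1}\infty\in{\bf P}^1(\bar K)
$$
takes at most $m$ values on $\F_i(h)$. We claim that
\begin{equation}
\hbox{if }\ x(y_1)=x(y_2)=x(y_3)\ \hbox{ then }\ y_2y_1^{-1}\ \hbox{ and }\ y_3y_1^{-1}\ \hbox{ commute as matrices.}\label{comm}
\end{equation}

Let $v=\p\in S$, and write $g_v(y_l)=a_lt_v^{-1}d_lt_v$ with $a_l\in G$ and $d_l\in D_v$. Then
$$
x(y_l)=a_lt_v^{-1}d_l\,u,\qquad\hbox{where}\quad u=t_vz_vh_v^{-1}z^{-1}\infty .
$$
By (\ref{gal}) an element $\tau\in I_v$ acts on $u$ as the diagonal element $t_v\xi_\tau^{-1}t_v^{-1}$ does. But $\tau$ acts trivially on the residue field, so $u$ reduces to $0$ or $\infty$. Both of these are fixed by the reduction of $D_v$. It follows that $a_1^{-1}a_l$ lies in the subgroup $G'\subset G$ which fixes the reduction of $t_v^{-1}u$.

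The order of $G$ is prime to the residue characteristic, so reduction embeds $G'$ in a Borel subgroup and $G'$ is cyclic. It contains the nontrivial group $\xi(I_v)$, so $t_vG't_v^{-1}$ is diagonal and lies in $D_v$. Thus $y_2y_1^{-1}$ and $y_3y_1^{-1}$ both lie in the conjugate of $D_v$ by $a_1t_v^{-1}$. The matrices in $D_v$ are diagonal modulo $\varpi^{1/5}$, and so the entries of
$$
(y_2y_1^{-1})(y_3y_1^{-1})-(y_3y_1^{-1})(y_2y_1^{-1})
$$
have absolute value at most $\Nm\p^{-1/5}$. The same holds for their conjugates, because $x({}^\sigma y)={}^\sigma x(y)$. At the other places we bound them by Lemma~2(a). If an entry were nonzero, the product formula would give $1\ll L^2N^{-1/5}$. Since $c\ge75/2$ we have $\lambda<1/10$, so this is impossible for large $N$. This proves (\ref{comm}).

Commuting $2\times2$ matrices span a space of dimension at most $2$. Hence the matrices $yz^{-1}$ with $y\in\F_i(h)$ lie in at most $m$ two-dimensional subspaces of $M_2(\bar K)$. Fix $y_0\in\F_i(h)$. The cone over $y_0{\cal B}z^{-1}$ is dense in a three-dimensional subspace $V$. For each of the two-dimensional subspaces choose a linear form which vanishes on it but not on $V$, and add further linear forms not vanishing on $V$ until there are $m$ in all. Their product is an element of $J$ which does not vanish on $y_0\cal B$. This contradicts the stability of $J$.~$\Box$

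\subsection*{4. Growth under Hecke correspondences}

In this section we show that Proposition~1 leaves little room for overlapping. Fix $\lambda$ and $m$ as in that proposition, fix $R>n$, and define $P$ by $(2P)^R=N^\lambda$. We assume that $N$ is sufficiently large, and we let implied constants depend on $\lambda$, $m$ and $R$. By the prime ideal theorem the number of neighbours of a point is
\begin{equation}
D=\sum_{\p\in\cal P}(\Nm\p+1)\gg\frac{P^2}{\log P}.\label{D}
\end{equation}

\medskip\noindent
{\bf Proposition 2.} {\sl The set of $h\in X$ with $\F_0(h)\ne\emptyset$ has measure $O(D^{n-R})$.}

\medskip
The proof follows the Pl\"ucker coordinates of $J_i(h)$ from one neighbour to the next. For each $0<d<n$ fix a decomposition over $\Q$ of the $d$-th exterior power of the space of forms of degree $m$ into irreducible representations of $PGL_2$, acting by right translation. These are spaces of binary forms of even degree, with the action $(k\cdot\varphi)(X_1,X_2)=\varphi((X_1,X_2)k)$.

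Let $J\subset W$ have dimension $d$ and let $\omega$ generate $\bigwedge^dJ$. A point $z\in Y(\bar K_v)$ identifies $W$ with the space of forms, and so turns $\omega$ into a tuple $\omega[z]$ of binary forms, with $\omega[kz]=k\cdot\omega[z]$. When a prime $\p\in\cal P$ is understood we write
$$
\omega_h=\omega[z_\p h_\p^{-1}].
$$
The norm $\|\cdot\|$ is the largest $\p$-adic absolute value of a coefficient. It is invariant under $PGL_2(\bar O_\p)$.

For a tuple $\eta$ of binary forms let $\Psi(\eta)$ be the alternating map
$$
(Z,Z')\mapsto\eta\wedge Z\eta\wedge Z'\eta\qquad(Z,Z'\in{\mathfrak{sl}}_2).
$$
Then $\Psi$ is equivariant, and its coordinates are cubic forms with integer coefficients in those of $\eta$. It vanishes exactly when the stabilizer in ${\mathfrak{sl}}_2$ of the line through $\eta$ has dimension at least $2$. In characteristic zero this means that a Borel subgroup stabilizes the line.

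\medskip\noindent
{\bf Lemma 3.} {\sl Suppose that $\F_i(h)\ne\emptyset$, and let $\omega$ belong to $J_i(h)$. For all but $O(1)$ primes $\p\in\cal P$, each nonzero form in the tuple $\omega_h$ has norm $\|\omega_h\|$, and $\|\Psi(\omega_h)\|=\|\omega_h\|^3$.}

\medskip\noindent
{\bf Proof:} Take $y_0\in\F_i(h)$, and scale $\omega$ so that one coefficient of $\omega[y_0]$ equals $1$. The space $J_i(h)$ is cut out by evaluation at fewer than $n$ of the matrices $yy_0^{-1}$ with $y\in\F_i(h)$. By Lemma~2(b), the coefficients of $\omega[y_0]$ and of $\Psi(\omega[y_0])$ therefore have bounded degree and height $P^{O(1)}$. Each nonzero one is thus a unit at all but $O(1)$ primes of $\cal P$. Moreover $\Psi(\omega[y_0])\ne0$ by Proposition~1(b). This proves the assertions for $\omega[y_0]$. Finally $\omega[y_0]=g_\p(y_0)\cdot\omega_h$, and $g_\p(y_0)\in PGL_2(\bar O_\p)$ for all but at most $R$ primes of $\cal P$.~$\Box$

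\medskip
Let $1\le i\le R$, suppose that $\F_{i-1}(h')\ne\emptyset$, and let $\omega$ belong to $J_{i-1}(h')$. If $h$ is a $\p$-neighbour of $h'$, call the step from $h'$ to $h$ {\it good} when, at $\p$,
\begin{equation}
\|\omega_h\|>\|\omega_{h'}\|\qquad\hbox{and}\qquad\|\Psi(\omega_h)\|<\|\omega_h\|^3.\label{good}
\end{equation}
This notion is invariant under $H(K)$.

\medskip\noindent
{\bf Lemma 4.} {\sl (a) If $\F_{i-1}(h')\ne\emptyset$, then at least $D/2$ of the steps from $h'$ are good.

\smallskip\noindent
(b) Any $h$ is reached by only $O(1)$ good steps from points $h'$ with $J_{i-1}(h')=J_i(h)$.}

\medskip\noindent
{\bf Proof:} (a) Discard the exceptional primes of Lemma~3 for $J_{i-1}(h')$, which account for $O(P)$ steps. Let $\p$ be another prime of $\cal P$, and scale $\omega$ so that $\|\omega_{h'}\|=1$. Let $\varphi$ be a nonzero form in $\omega_{h'}$ of the largest possible degree $\kappa$. Then $\|\varphi\|=1$, and $\kappa>0$ because $J_{i-1}(h')$ is not stable under $H$.

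The $\p$-neighbours $h$ of $h'$ have
$$
\omega_h=\delta k\cdot\omega_{h'},\qquad\delta={\rm diag}(\varpi^{-1/2},\varpi^{1/2}),\quad k\in SL_2(O_\p),
$$
and they correspond to the points $(k_{11}:k_{12})\in{\bf P}^1(O_\p/\p)$. The coefficient of $X_1^\kappa$ in $k\cdot\varphi$ is $\varphi(k_{11},k_{12})$, which is a unit for all but at most $\kappa$ of them. Suppose that it is a unit. Since $\delta$ multiplies $X_1^aX_2^b$ by $\varpi^{(b-a)/2}$, we get $\|\omega_h\|=\Nm\p^{\kappa/2}>1$. Also $\varpi^{\kappa/2}\omega_h$ is congruent modulo $\varpi$ to a tuple whose forms of degree $\kappa$ are multiples of $X_1^\kappa$ and whose other forms are zero. The map $\Psi$ vanishes on such a tuple, so (\ref{good}) holds. Altogether only $O(P)$ steps fail to be good, and (a) follows from (\ref{D}).

(b) All the steps in question involve the same $\omega$, the one which belongs to $J_i(h)$. By Lemma~3 and the second condition in (\ref{good}), only $O(1)$ primes can occur. Let $h'$ and $h''$ be distinct $\p$-neighbours of $h$. For suitable representatives modulo $U_\p$ we have $\omega_{h'}=\delta\cdot\omega_h$ and $\omega_{h''}=\delta^{-1}\cdot\omega_h$. Hence $\max(\|\omega_{h'}\|,\|\omega_{h''}\|)\ge\|\omega_h\|$. By the first condition in (\ref{good}), each prime therefore gives at most one step.~$\Box$

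\medskip\noindent
{\bf Proof of Proposition 2:} For $0\le d<n$ let $\alpha_{i,d}$ be the measure of the set of $h\in X$ with $\dim J_i(h)\le d$. For such $h$ the set $\F_i(h)$ is nonempty. We must bound $\alpha_{0,n-1}$.

Consider the good steps which start at points $h'$ with $\dim J_{i-1}(h')\le d$. Hecke correspondences are self-adjoint, so the number of these steps which leave a point and the number which reach it have the same integral over $X$. By Lemma~4(a) the first integral is at least $D\alpha_{i-1,d}/2$.

The end point $h$ of such a step has $J_i(h)\subset J_{i-1}(h')$. If $\dim J_i(h)=d$ then the two spaces are equal, and $h$ is reached $O(1)$ times by Lemma~4(b). Otherwise $\dim J_i(h)\le d-1$, and $h$ is reached at most $D$ times. Hence
$$
\alpha_{i-1,d}\ll D^{-1}\alpha_{i,d}+\alpha_{i,d-1}\qquad(1\le i\le R,\quad1\le d<n).
$$
We have $\alpha_{i,0}=0$ by Proposition~1(a), and $\alpha_{R,d}\le\vol(X)=2$. Descending induction on $i$ now gives $\alpha_{i,d}\ll D^{d+i-R}$.~$\Box$

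\subsection*{5. Counting newforms and quintic fields}

We now compare the upper bound of Proposition~2 with the lower bound of Lemma~2(c).

\medskip\noindent
{\bf Proposition 3.} {\sl The number of cocycles $\Gamma\to G$ which are unramified at all $\p\notin S_0$ not dividing $\q$ is $O(\Nm\q^{\,\theta+\e})$. The number of these with $e_v\in\{1,5\}$ for all $v\notin S_0$ is $O(\Nm\q^{\,\theta'+\e})$.}

\medskip\noindent
{\bf Proof:} For a packet with $N$ large, Lemma~2(c), Proposition~2 and (\ref{D}) give
$$
\#{\cal C}\ll N^{1+\e}D^{n-R}\ll N^{1-2\lambda(1-n/R)+2\e}.
$$
Take $\lambda$ close to $3\pi/(16\sqrt c)$, which fixes $m$ and $n$, and then take $R$ large. We obtain
$$
\#{\cal C}\ll N^{1-3\pi/(8\sqrt c)+3\e}.
$$
For bounded $N$ this holds by Hermite's theorem. The number $1-3\pi/(8\sqrt c)$ is $\theta$ for $c=60$ and $\theta'$ for $c=75/2$.

For $v\notin S_0$ the restriction of a cocycle to $\Gamma_v$ is determined by its values on two generators of the tame quotient. So the cocycles to be counted fall into $O(\Nm\q^\e)$ packets, each with $N\le\Nm\q$.~$\Box$

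\medskip
We apply this to two groups. First let $G\cong A_5$ be the stabilizer of the zeros of Klein's form $X_1X_2(X_1^{10}+11X_1^5X_2^5-X_2^{10})$. The Galois action on $G$ is a homomorphism $\rho_0:\Gamma\to{\rm Aut}(A_5)=S_5$. If ${}^\sigma\zeta_5=\zeta_5^a$ then $\sigma$ sends the rotation $x\mapsto\zeta_5x$ to its $a$-th power. This power is conjugate to the rotation in $G$ exactly when $a\equiv\pm1$ (mod $5$). Thus the sign of $\rho_0$ is the character of $K(\sqrt5)/K$.

If $\rho:\Gamma\to S_5$ is any homomorphism with this sign, then $\xi_\sigma=\rho(\sigma)\rho_0(\sigma)^{-1}$ is a cocycle with values in $G$. It determines $\rho$ and agrees with it on $I_v$ for $v\notin S_0$. So by Proposition~3
\begin{equation}
\#\{\rho:\Gamma\to S_5\,;\ {\rm sgn}\,\rho={\rm sgn}\,\rho_0,\ \rho\hbox{ unramified outside }5\q\infty\}\ll\Nm\q^{\,\theta+\e}.\label{S5}
\end{equation}
This contains Theorem~2.

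Second, let $G\cong S_4$ be the stabilizer of $\{0,\infty,\pm1,\pm i\}$. Since ${\rm Aut}(S_4)=S_4$, the same construction gives the same bound for the number of all homomorphisms $\Gamma\to S_4$ unramified outside $\q\infty$.

\medskip
For Theorem~1 it is enough, by the theory of newforms and the divisor bound, to count the newforms with character $\chi$ and level dividing $\q$. By the theorem of Rogawski and Tunnell \cite{RT}, each of them has an irreducible Artin representation $\Gamma\to GL_2({\bf C})$, unramified outside $\q\infty$ and of determinant $\chi$, whose Frobenius traces are its Hecke eigenvalues. This representation determines the newform.

If the form is not dihedral, then its projective representation is conjugate to one with values in a fixed copy of $S_4$ or $A_5$. As $\sqrt5\in K$, the two bounds above leave $O(\Nm\q^{\,\theta+\e})$ possibilities for it. Two lifts with the same determinant differ by a quadratic character unramified outside $\q\infty$, and there are $O(\Nm\q^\e)$ such characters.

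A dihedral form is induced from a ray class character $\psi$, of conductor $\mathfrak f$, of a quadratic extension $E/K$, and ${\mathfrak d}_{E/K}\Nm_{E/K}{\mathfrak f}$ divides $\q$. There are $O(\Nm\q^\e)$ choices for $E$ and $\mathfrak f$. The restriction of $\psi$ to the ideles of $K$ is determined by $\chi$. If ${\mathfrak f}_0={\mathfrak f}\cap O_K$ then $\Nm{\mathfrak f}_0\ge\Nm{\mathfrak f}^{1/2}$, so the number of choices for $\psi$ is at most
$$
h^+(E)\,\frac{\#(O_E/{\mathfrak f})^\times}{\#(O_K/{\mathfrak f}_0)^\times}
\ll(\Nm{\mathfrak d}_{E/K}\,\Nm{\mathfrak f})^{1/2+\e}\le\Nm\q^{1/2+\e},
$$
where $h^+$ is the narrow class number. This completes the proof of Theorem~1.

\medskip
For the Corollary, recall that a homomorphism ${\bf T}_q\to{\bf F}_5$ is given by the Frobenius traces of a semisimple representation of ${\rm Gal}(\bar\Q/\Q)$ in $GL_2({\bf F}_5)$, unramified outside $5q\infty$ and with cyclotomic determinant \cite[Th\'eor\`eme 6.7]{DS}. Under $PGL_2({\bf F}_5)\cong S_5$ the sign becomes the determinant modulo squares. So the projective representation is one of those counted in (\ref{S5}), and it has $O(q^\e)$ lifts of this kind. If $q$ is squarefree then $J_0(q)$ is semistable, so inertia at each prime $p\ne5$ acts unipotently. The second part of Proposition~3 then applies.

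\medskip\noindent
{\bf Remark:} An element of order $5$ in $PGL_2$ has ${\rm tr}^2/\det=(3\pm\sqrt5)/2$. If $\sqrt5\notin K$, the Galois action on any stable icosahedral subgroup therefore includes an outer automorphism. Its cocycles then describe the quintic algebras of discriminant $5$ modulo squares, not those of square discriminant. This is why the method says nothing new about icosahedral forms over $\Q$: base change to $\Q(\sqrt5)$ gives only the exponent $2\theta$.

\end{document}
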